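\documentclass[openany]{amsbook}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mh}{\widehat{\mathcal{M}}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Moduli spaces in nice Heegaard diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a nice Heegaard diagram, the holomorphic disks of Maslov index one
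that miss the basepoints are the empty embedded bigons and squares.
This theorem of Sarkar and Wang computes the hat version of Heegaard
Floer homology. It does not describe the moduli spaces of higher index,
from which a Floer homotopy type would be built. For grid diagrams,
Sarkar constructed combinatorial balls to stand in for these spaces,
and left open whether they are the true ones.

We determine the moduli spaces of all indices in every admissible nice
diagram. For a flat complex structure on the Heegaard surface, every
holomorphic disk missing the basepoints is regular, and every component
of every compactified moduli space is a closed ball. The components and
their faces can be read off from the bigons and the squares. Thus the
whole holomorphic flow category of the hat theory is combinatorial, for
every closed three-manifold. For grid diagrams, the true moduli spaces
are Sarkar's.
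\end{abstract}

\maketitle

\chapter{Unfinished business}

A Floer complex is what remains of a large family of moduli spaces
after all but the zero-dimensional ones have been thrown away. We are
going back for the rest.

\section{Nice diagrams}

For us, a Heegaard diagram is a closed connected oriented surface
$\Sigma$ with two transverse families $\alpha_1,\ldots,\alpha_n$ and
$\beta_1,\ldots,\beta_n$ of disjoint circles, and a non-empty finite
set of basepoints away from the circles. The points of
$\alpha\cap\beta$ are \emph{vertices}, and the components of
$\Sigma\setminus(\alpha\cup\beta)$ are \emph{regions}. A
\emph{generator} is a set of $n$ vertices, its coordinates, with one on
each circle. We assume that generators exist.

A \emph{domain} from $\x$ to $\y$ is an integer combination of regions
whose boundary runs from $\x$ to $\y$ along the $\alpha$ circles.
\emph{Throughout this paper, domains have coefficient zero at all
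basepoints.} A domain is \emph{positive} if it has no negative
coefficient. Its Maslov index is written $\mu$.

\begin{defn}
A diagram is nice if every region without a basepoint is a bigon or a
square. It is admissible if no non-zero positive domain has as its
boundary a sum of whole circles.
\end{defn}

Let $S=[0,1]\times\R$, with coordinate $s=\sigma+it$. Fix a complex
structure on $\Sigma$, and give $\Sym^n(\Sigma)$ the induced one. A
\emph{holomorphic disk} from $\x$ to $\y$ is a holomorphic map
$u:S\to\Sym^n(\Sigma)$ which sends the side $\sigma=1$ to
$\T_\alpha=\prod\alpha_i$ and the side $\sigma=0$ to
$\T_\beta=\prod\beta_i$, and which tends to $\x$ and $\y$ as
$t\to-\infty$ and $t\to+\infty$ \cite{OS}. We write $\M(D)$ for the
space of disks with domain $D$, and $\Mh(D)$ for its quotient by
translation.

\begin{thm}\cite{SW,Sa}\label{thm:sw}
Every closed oriented three-manifold has an admissible nice diagram,
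and one can be found algorithmically. In a nice diagram, a domain $D$
of index one has a holomorphic representative if and only if it is an
embedded bigon or square, with convex corners, that has no coordinate
of $\x$ or $\y$ in its interior. In that case $\Mh(D)$ is one point.
\end{thm}

We call these bigons and squares \emph{elementary} domains. Admissible
nice diagrams also exist for knots and links \cite{SW}, and for
balanced sutured manifolds \cite{Ju}, where one caps the boundary of
the surface with disks containing basepoints. From now on we fix an
admissible nice diagram.

\section{Flow categories}

A \emph{broken disk} is a sequence $(u^1,\ldots,u^r)$ of non-constant
disks, its \emph{levels}, each taken up to translation and each
starting where the previous one ends. For $D\neq0$, let $\Mb(D)$ be the
space of broken disks with total domain $D$. No sphere or disk bubbles
need to be added, since the domain of a bubble would violate
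admissibility.

We use the compactness and gluing theorem of Floer theory in the
following form. A disk is \emph{regular} if its linearized
Cauchy--Riemann operator is surjective.

\begin{thm}\cite[Appendix A]{BC}\label{thm:gluing}
Suppose that all disks in all the spaces $\M(D)$ are regular. Then
$\M(D)$ is a smooth manifold of dimension $\mu(D)$, and $\Mb(D)$ is a
compact topological manifold with corners, with interior $\Mh(D)$. A
broken disk with $r$ levels has a neighborhood of the form
$V\times[0,1)^{r-1}$, where $V$ is a neighborhood in the product of the
spaces $\Mh$ of its levels. The $j$-th coordinate of $[0,1)^{r-1}$
vanishes exactly where the $j$-th break persists.
\end{thm}

The energy bounds needed here are in \cite{OS}, and Perutz \cite{Pe}
places the tori in the usual Lagrangian setting. See also \cite{La} for
smooth structures, which we do not need.

The spaces $\Mb(D)$, with concatenation as composition, form the
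\emph{flow category} of the diagram. Cohen, Jones and Segal \cite{CJS}
showed how a framed flow category gives a stable homotopy type refining
Floer homology. Theorem \ref{thm:sw} describes the zero-dimensional
part of the flow category. Lipshitz, Manolescu and Wang \cite{LMW}
proved its analogue for rigid triangles, and Ozsv\'ath, Stipsicz and
Szab\'o \cite{OSS} reproved invariance of the homology combinatorially.

\section{Fake moduli spaces}

The best known nice diagrams are the grid diagrams of Manolescu,
Ozsv\'ath and Sarkar \cite{MOS}. Take a grid diagram of a knot, and use
its $X$ markings as the basepoints, so that domains may cross the $O$
markings. For a positive domain $D$ starting at $\x$, let $I(D)$ be the
poset of domains $E$ starting at $\x$ such that $E$ and $D-E$ are both
positive.

\begin{thm}\cite{Sa,Sa2}\label{thm:shell}
The poset $I(D)$ is graded by the index, its covering relations are
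given by elementary domains, and it is shellable. There is a regular
cell complex, homeomorphic to a ball, with one cell for each chain in
$I(D)$ containing both $0$ and $D$, in which refining a chain
corresponds to passing to a face.
\end{thm}

(The proof that $D$ is a sum of elementary domains is corrected in
\cite{MS}.) Sarkar called this ball the \emph{fake moduli space}, and
left open whether it is always homeomorphic to the real one. Later work
on knot Floer homotopy has also used models in place of holomorphic
curves. Manolescu and Sarkar \cite{MS} build framed models by
obstruction theory, and Tao \cite{Tao} makes the low-dimensional ones
explicit.

\section{The real ones}

We first choose the complex structure. Give each edge of the graph
$\alpha\cup\beta$ length one, and let the edges meet at right angles.
Fill each square region with a unit square. Fill each bigon region with
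the quotient of a unit square by the half turn about its center, which
has two sides and one cone point of angle $\pi$. Continue the metric a
short way into the regions with basepoints.

This gives an open set $\Sigma^\circ\subset\Sigma$ containing
$\alpha\cup\beta$ and the supports of all domains. Away from the cone
points it has oriented local coordinates $z=x+iy$, unique up to
$z\mapsto\pm z+c$, in which the $\alpha$ circles are horizontal and the
$\beta$ circles are vertical. The resulting complex structure extends
over the cone points. We extend it arbitrarily over the rest of
$\Sigma$, and call the result \emph{flat}.

Next we describe the combinatorial answer.

\begin{defn}
A decomposition of a domain $D$ is a sequence of elementary domains,
each starting where the previous one ends, whose sum is $D$. A switch
replaces two consecutive terms by another two-term decomposition of
their sum. The category $\Cat$ has the generators as objects, and
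decompositions up to switches as morphisms.
\end{defn}

Let $m$ be a non-identity morphism of $\Cat$. For each way of writing
$m=m_1\cdots m_r$ as a product of non-identity morphisms, take a cube
$[0,1]^{r-1}$. Identify the face where the $j$-th coordinate is $0$
with the cube obtained by multiplying $m_j$ and $m_{j+1}$ together.
Call the resulting finite complex $W(m)$. Juxtaposition, with a
coordinate $1$ inserted in the middle, gives maps
$W(m)\times W(m')\to W(mm')$. This is the Boardman--Vogt resolution of
$\Cat$ \cite{BV}.

\begin{thm}\label{thm:main}
Take an admissible nice diagram with a flat complex structure, and a
non-zero domain $D$.
\begin{enumerate}
\item Every disk in $\M(D)$ is regular.
\item The components of $\Mb(D)$ correspond bijectively to the
decompositions of $D$ up to switches. In particular, $D$ has a
holomorphic representative if and only if it has a decomposition.
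\item Every component is homeomorphic to a closed ball of dimension
$\mu(D)-1$.
\item There are homeomorphisms from the complexes $W(m)$ to the
corresponding components which carry juxtaposition to concatenation.
\end{enumerate}
\end{thm}

By the first part, the flat complex structure can be used without
perturbation to define the Floer complex. Together with Theorem
\ref{thm:sw}, the other parts give an algorithm that takes a closed
three-manifold and produces the entire holomorphic flow category of its
hat theory. They also settle Sarkar's question.

\begin{thm}\label{thm:grid}
In a grid diagram of a knot, with the usual complex structure on the
torus, let $D$ be a non-zero positive domain missing the $X$ markings.
Then $\Mb(D)$ is homeomorphic, cell by cell, to the fake moduli space
of $D$.
\end{thm}

The proof of Theorem \ref{thm:main} has an analytic half and a
combinatorial half. In the first, we find a function without critical
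points on each moduli space of positive dimension. Its flow pushes the
whole space into a small neighborhood of part of the boundary. In the
second, we show that this part of the boundary is contractible.

Several of the ideas have older sources. Regularity without
perturbation is a familiar four-dimensional phenomenon \cite{HLS}, and
we think of disks as curves in $\Sigma\times S$ following Lipshitz
\cite{Li}. Our functions were suggested by the use of periods as
coordinates on spaces of complex Lagrangians, as in \cite{Hi}. The
combinatorial half adapts the polygons of Harder and Narasimhan
\cite{HN}, in the spirit of \cite{Gr}.

\chapter{The world is flat}

This chapter contains the analysis. All of it rests on one feature of
nice diagrams, namely that the quadratic differential $dz^2$ has no
zeros on $\Sigma^\circ$. It only has simple poles, at the cone points.

\section{Transversality}

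Let $\wt\Sigma\to\Sigma^\circ$ be the double cover, branched at the
cone points, on which $dz$ is a holomorphic one-form. This form has no
zeros. A function is \emph{odd} if the deck involution changes its
sign. We write $dA$ for the flat area form and $A(D)$ for the area of a
domain.

A disk $u$ determines the complex curve
$$C=\{(p,s): p\in u(s)\}\subset\Sigma\times S.$$
The projection $C\to S$ has degree $n$. Near the boundary and the ends
of $S$ it has $n$ distinct sheets, so $C$ is reduced, though it may be
singular. Its boundary has one arc on each $\alpha$ circle and one on
each $\beta$ circle. Let $F$ be its normalization.

A component of $F$ is \emph{trivial} if it maps to a single vertex of
$\Sigma$. Every other component maps into the support of the domain.
Hence $C\subset\Sigma^\circ\times S$. Let $\wt C$ be the preimage of
$C$ in $\wt\Sigma\times S$, and let $\wt F$ be its normalization.

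The linearized operator at $u$ is $\dbar$ on $E=u^*T\Sym^n(\Sigma)$,
with boundary values in the real subbundle $\Lambda$ tangent to the two
tori. Write $K_u$ for its kernel. The cotangent space of
$\Sym^n(\Sigma)$ at a divisor $\Delta$ is canonically
$H^0(\Delta,T^*\Sigma|_\Delta)$. Therefore a holomorphic section of
$E^*$ is the same thing as a holomorphic section of $T^*\Sigma$ over
the curve $C$.

\begin{thm}\label{thm:regular}
Every disk $u\in\M(D)$ is regular.
\end{thm}

\begin{proof}
An element of the cokernel is a holomorphic section $\xi$ of $E^*$
which decays at the ends and satisfies $\re\langle\xi,e\rangle=0$ for
$e\in\Lambda$. Regard $\xi$ as a section of $T^*\Sigma$ over $F$. Since
$dz^2$ has no zeros, $\xi^2/dz^2$ is a holomorphic function on $F$. It
is real on the boundary, because $\xi/dz$ is imaginary on the $\alpha$
arcs and real on the $\beta$ arcs. It also tends to zero at the ends.
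By the maximum principle its imaginary part vanishes, so it is locally
constant, and hence zero.
\end{proof}

Theorem \ref{thm:gluing} now applies. We use the letter $m$ for a
connected component of one of the spaces $\Mb(D)$, and write $\Mb(m)$,
$\Mh(m)$ and $\M(m)$ for the component, its interior, and the
corresponding space of parametrized disks. All three are connected. A
component has an index $\mu(m)\geq1$ and an area $A(m)>0$.
Concatenation is continuous, so it defines an associative product
$m_1m_2$ on components. We will see at the very end that these are the
morphisms of $\Cat$.

We also need the usual exponential decay, which is explicit here.
Suppose $u_k$ converges to a broken disk $(u^1,\ldots,u^r)$, where
$r=1$ is allowed. There are then times $T_k^1<\cdots<T_k^r$, with gaps
$$L_k^j=T_k^{j+1}-T_k^j\longrightarrow\infty,$$
such that the translate of $u_k$ centered at $T_k^j$ converges to $u^j$
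on compact sets.

For a large constant $R$, outside the \emph{windows}
$|t-T_k^j|\leq R$ the disk $u_k$ consists of $n$ sheets, each close to
a vertex. Use the flat coordinate centered at that vertex. Each sheet,
and each component of a vector $v\in K_{u_k}$, is then a holomorphic
function which is real on one side of the strip and imaginary on the
other. It is therefore a real series in the functions
$ie^{i(l+1/2)\pi s}$, $l\in\Z$. Fix a metric on $\Sym^n(\Sigma)$. We
conclude that the sheets, and all vectors $v\in K_{u_k}$ of unit $L^2$
norm, are bounded together with their derivatives by
\begin{equation}\label{eq:decay}
\mathrm{const}\cdot e^{-\pi d/2},\qquad
d=\text{distance to the nearest window},
\end{equation}
with a constant independent of $k$.

\section{Moments}

Each circle $\alpha_i$ has two lifts to $\wt\Sigma$. Choose an odd
smooth function $\chi_i$ on $\wt\Sigma$, supported in thin collars of
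these lifts, which depends only on $y$ in each collar and equals $\pm1$
on the lifts. Then $\rho_i=\del\chi_i/\del y$ descends to
$\Sigma^\circ$. Put
$$h_i(D)=\int_D\rho_i\,dA.$$
Since $\rho_i\,dA=-d(\chi_i\,dx)$, this is, up to a fixed sign, the
signed length of $\del D$ along $\alpha_i$.

Fix $i$ and a real number $\nu$, and put $\rho=\rho_i-\nu$. Note that
$\rho\,dy$ is a closed form on $\wt\Sigma$. Define
$$w(D)=\int_D\rho\,dA=h_i(D)-\nu A(D),\qquad
f(u)=\int_F t\rho\,dA.$$
We call $f$ the \emph{moment}. Translating $u\in\M(D)$ forward by $T$
adds $Tw(D)$ to it.

After shrinking $\Sigma^\circ$ slightly, choose a continuous function
$\psi$ on it with $\psi_{xx}+\psi_{yy}=\rho$. Such a function is
obtained by solving the Poisson equation on $\Sigma$, with a
compensating mass near a basepoint. Its lift to $\wt\Sigma$ is smooth.
Put
$$\tau=-\psi_y\,dx+\psi_x\,dy=\re(-2i\psi_z\,dz),$$
so that $d\tau=\rho\,dA$.

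\begin{lem}\label{lem:smooth}
The moment is smooth on $\M(D)$, and for $v\in K_u$,
\begin{equation}\label{eq:df}
df(v)=-\int_{\del F}\tau(v)\,dt.
\end{equation}
\end{lem}

\begin{proof}
On $F$ we have $dt\wedge\tau=-d\psi\wedge d\sigma$. The integral of
this form depends only on the values of $\psi$ at $\x$ and $\y$,
because $\sigma$ is constant on boundary arcs. By Stokes' theorem,
$$f(u)=\int_{\del F}t\,\tau+\mathrm{const}.$$
Along $\del S$ the sheets are distinct and decay exponentially, so this
expression depends smoothly on $u$, even where $C$ is singular. Along
the boundary $v$ is tangent to the circles. Hence the variation is
$\int_{\del F}t\,d(\tau(v))$, and we integrate by parts.
\end{proof}

The next definition explains why a moment cannot have an isolated
critical point.

\begin{defn}
A potential for $u$ is a continuous odd function $H$ on $\wt C$ which
vanishes on the $\alpha$ arcs and satisfies $dH=\rho\,dy$ on $\wt F$.
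\end{defn}

\begin{lem}\label{lem:potential}
The following statements hold.
\begin{enumerate}
\item If $df=0$ at $u$, then $u$ has a potential.
\item If $u$ has a potential, then $f(u)=0$.
\item If $u_k$ converges to a broken disk whose levels all have
potentials, then $u_k$ has a potential for large $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a smooth section $\xi_0$ of $E^*$ such that
$\re\langle\xi_0,e\rangle=\tau(e)$ for $e\in\Lambda$. We may take it to
converge exponentially, with its derivatives, to constants at the ends.
By \eqref{eq:df} and Stokes' theorem, every $v\in K_u$ satisfies
$$df(v)=-\im\int_S\langle\dbar\xi_0,v\rangle\wedge ds.$$
This is zero by assumption. By the Fredholm alternative,
$\dbar\xi_0=\dbar\xi_1$ for a decaying section $\xi_1$ with
$\re\langle\xi_1,e\rangle=0$ for $e\in\Lambda$. Thus $\xi=\xi_0-\xi_1$
is a bounded holomorphic section of $T^*\Sigma$ over $C$, whose real
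part agrees with $\tau$ on vectors tangent to the circles.

Consider the function
$$\Phi=-2i\psi_z-\xi/dz.$$
It is odd and continuous on $\wt C$, and smooth on $\wt F$. We have
$\re\Phi=0$ on the $\alpha$ arcs and $\im\Phi=0$ on the $\beta$ arcs.
If $\chi(y)$ is a local primitive of $\rho\,dy$, then
$$\del_{\bar z}(-2i\psi_z+\chi)=-i\rho/2+i\rho/2=0.$$
Therefore $\omega=d\Phi+\rho\,dy$ is a holomorphic one-form on $\wt F$.
It decays exponentially at the ends, by the series expansion used for
\eqref{eq:decay}. Its real part vanishes along the $\alpha$ arcs, and
$\im\omega=d\im\Phi$. Hence
$$\int_{\wt F}\re\omega\wedge\im\omega
=-\int_{\del\wt F}\im\Phi\,\re\omega=0.$$
It follows that $\omega=0$, and $H=-\re\Phi$ is a potential.

(2) On $\wt F$ we have $dz\wedge ds=0$, and so
$dt\wedge dx=-d\sigma\wedge dy$. The form $tH\,dx$ vanishes on the
whole boundary, and $H\,dy$ is closed. Therefore
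$$2f(u)=\int_{\wt F}t\,dx\wedge dH=\int_{\wt F}H\,dt\wedge dx
=-\int_{\wt F}d(\sigma H\,dy).$$
The last integral is zero, since $dy=0$ on the $\alpha$ arcs and
$\sigma=0$ on the $\beta$ arcs.

(3) The local primitives of $\rho\,dy$ form a locally constant sheaf on
$\wt\Sigma\times S$, and a potential is a section of this sheaf over
$\wt C$. A section over a compact set extends to a neighborhood, and
here the extension may be taken to be odd and to vanish along the
$\alpha$ circles. For large $k$ this defines $H$ on the curve of $u_k$
inside each window.

Outside the windows each sheet lies in a small disk about a vertex.
There we let $H$ be the primitive that vanishes along the $\alpha$
circle. The potentials of the levels have this same form near their
ends, so the definitions agree.
\end{proof}

\section{Flows}

We measure tangent vectors to $\M(D)$ by their $L^2$ norm on $S$.

\begin{lem}\label{lem:limit}
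Suppose $u_k\in\M(m)$ converges to a broken disk $(u^1,\ldots,u^r)$,
with $u^j\in\M(m_j)$. Then
\begin{equation}\label{eq:norm}
\|df\|^2_{u_k}\longrightarrow\sum_j\|df\|^2_{u^j}.
\end{equation}
If moreover $w(m)=0$, then
\begin{equation}\label{eq:asymp}
f(u_k)=-\sum_{j=1}^{r-1}w(m_1\cdots m_j)\,L_k^j+O(1).
\end{equation}
\end{lem}

\begin{proof}
Choose an orthonormal basis of each $K_{u_k}$. By elliptic estimates,
after passing to a subsequence these vectors converge on compact sets
around each time $T^j_k$. By \eqref{eq:decay} no mass is lost between
the windows, so the limits form an orthonormal set in
$\bigoplus_jK_{u^j}$. This set is a basis, since
$\mu(m)=\sum\mu(m_j)$ and all disks are regular. By \eqref{eq:df} and
\eqref{eq:decay}, the values of $df$ converge as well. As this applies
to every subsequence, \eqref{eq:norm} follows.

For the second statement, let $\Omega(T)$ be the integral of $\rho\,dA$
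over the part of $F$ where $t\leq T$. Since $w(m)=0$, integration by
parts gives $f=-\int_\R\Omega(T)\,dT$. The function $\Omega$ is bounded
in the windows. Between the $j$-th window and the next, it equals
$w(m_1\cdots m_j)$ up to an error bounded as in \eqref{eq:decay}.
Before the first window and after the last, it equals zero up to such
an error.
\end{proof}

For a component $m$, we now take $\nu$ to be its \emph{slope}
$h_i(m)/A(m)$. Then $w(m)=0$, and $f$ descends to $\Mh(m)$.

\begin{thm}\label{thm:dichotomy}
With this choice of $\nu$, one of the following holds.
\begin{enumerate}
\item[(a)] Every disk in $\M(m)$ has a potential, and $f$ vanishes
identically.
\item[(b)] There is a diffeomorphism $\Mh(m)\cong N\times\R$ under
which $f$ is the projection to $\R$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that $\inf\|df\|=0$ on $\M(m)$. Take a sequence with
$\|df\|\to0$ which converges to a broken disk. By \eqref{eq:norm} every
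level of the limit is a critical point of $f$. By Lemma
\ref{lem:potential}, some disk in $\M(m)$ has a potential.

The same lemma shows that the set of disks with a potential is open,
that $f$ vanishes on it, and that it contains all critical points. It
therefore equals the critical set, which is closed. Since $\M(m)$ is
connected, (a) holds.

Otherwise, $V=\nabla f/\|\nabla f\|^2$ is a bounded vector field on
$\M(m)$. It is invariant under translation and satisfies $df(V)=1$. To
get (b), it suffices to show that $V$ is complete.

Along a flow line defined on a bounded interval, the $L^2$ distance
between a disk and the initial disk stays bounded. Suppose the flow
line leaves every compact subset of $\M(m)$. Then a sequence $u_k$ on
it converges to a broken disk with $T_k^r\to+\infty$ or
$T_k^1\to-\infty$. The two cases are symmetric, so assume the former.
The last level starts at a generator different from $\y$, by
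admissibility. The disks $u_k$ are close to this generator on
arbitrarily long intervals of large $t$, where the initial disk is
close to $\y$. So the $L^2$ distance tends to infinity, which is a
contradiction.
\end{proof}

The roles of $\alpha$ and $\beta$ can be exchanged by reversing the
orientation of $\Sigma$ and replacing $s$ with $1-\bar s$. This
preserves $t$ and the moduli spaces. Everything above therefore applies
equally to the $\beta$ circles, and each component carries $2n$
moments, one for each circle.

\begin{thm}\label{thm:rigid}
If $\mu(m)\geq2$, then alternative (b) holds for at least one of the
$2n$ moments.
\end{thm}

\begin{proof}
Assume that (a) holds for all of them, and fix $u\in\M(m)$. We will
show that $u$ comes from a flat rectangle. Let $\nu_i$ be the slope for
$\alpha_i$, let $H_i$ be a corresponding potential, and put
$G_i=\chi_i-H_i$. This is a continuous odd function on $\wt C$ with
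$dG_i=\nu_i\,dy$. It equals $\pm1$ over the arc on $\alpha_i$, and $0$
over the other $\alpha$ arcs.

Let $C'$ be a connected component of $C$ which contains a non-trivial
component. Let $I$ index the $\alpha$ circles on which it has boundary.
We claim that $\nu_i\neq0$ for $i\in I$. Otherwise $|G_i|$ is constant
on $C'$, which forces $I=\{i\}$. Also $h_i(m)=0$, so the domain of $C'$
has no boundary on the $\alpha$ circles. This contradicts
admissibility. In particular $C'$ contains no trivial component.

For $i\in I$ put $Y_i=G_i/\nu_i$, so that $dY_i=dy$. On $\wt F$ this is
a bounded harmonic function, constant on each $\alpha$ arc, with zero
normal derivative on the $\beta$ arcs. Over a non-trivial component of
$F$ it is not constant. By the maximum principle it cannot vanish on
all the $\alpha$ arcs there. So every non-trivial component contains
the arc on $\alpha_i$. Hence there is just one such component $F_0$,
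and it is the normalization of $C'$. Let $\wt F_0\subset\wt F$ be its
preimage.

For distinct $i,j\in I$, the difference $Y_i-Y_j$ is odd and locally
constant on $\wt F_0$. It is non-zero over $\alpha_i$, and it would be
zero over any third $\alpha$ arc. Thus $|I|\leq2$. If $|I|=2$, the
existence of this function shows that $\wt F_0$ consists of two copies
of $F_0$, and we let $Q$ be one of them. If $|I|=1$, then $\wt F_0$ is
connected, since otherwise $Y_i$ would be constant on each copy. In
that case we let $Q=\wt F_0$.

In both cases $Q$ is connected, it has exactly two $\alpha$ arcs and
two $\beta$ arcs, and it carries a function $Y$ with $dY=dy$. The same
argument for the $\beta$ circles gives a function $X$ on $Q$ with
$dX=dx$. By the maximum principle, the holomorphic function $X+iY$
sends the four arcs to the four sides of a rectangle, and the interior
of $Q$ to the interior of that rectangle. By the Hopf boundary lemma,
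$X$ is strictly monotone along each $\alpha$ arc. So the map has degree
one, and $Q$ is a flat rectangle.

There are only countably many locally isometric maps of rectangles to
$\wt\Sigma$ with corners over vertices. Given such a map, the harmonic
function $\sigma$ is determined by its boundary values, and $t$ is
determined up to a constant. Thus $\Mh(m)$ is countable. It is a
manifold of dimension $\mu(m)-1$, so $\mu(m)=1$.
\end{proof}

\chapter{Slippery slopes}

We have found a flow that carries a moduli space off to its boundary.
In this chapter we work out where it ends up.

\section{Factorizations}

A \emph{factorization} of a component $m$ is an ordered list of
components with $m=m_1\cdots m_r$ and $r\geq2$. The factorizations are
the simplices of a finite $\Delta$-complex $P(m)$. The one just written
has dimension $r-2$, and its faces are obtained by multiplying adjacent
factors. Its vertices are the pairs
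$(m_1\cdots m_j,\,m_{j+1}\cdots m_r)$. They are distinct, because their
first factors have distinct areas. The link of the simplex is the join
$P(m_1)*\cdots*P(m_r)$.

Fix one of the $2n$ circles, and let $h$ be the corresponding signed
length. The \emph{polygon} of a factorization is the broken line in the
plane through the points
$$\bigl(A(m_1\cdots m_j),\,h(m_1\cdots m_j)\bigr),\qquad 0\leq j\leq r.$$
In particular, each vertex of $P(m)$ gives a point in the plane.

\begin{defn}
A vertex $(m_1,m_2)$ of $P(m)$ is high if its point lies strictly above
the chord from the origin to $(A(m),h(m))$. The subcomplex $P_+(m)$
consists of the simplices all of whose vertices are high.
\end{defn}

In the notation of Theorem \ref{thm:dichotomy}, a vertex is high
exactly when $w(m_1)>0$.

\begin{lem}\label{lem:hn}
Suppose $P_+(m')$ is empty or contractible for every component $m'$ of
smaller index than $m$. Then every connected component of $P_+(m)$ is
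contractible.
\end{lem}

\begin{proof}
Call a simplex \emph{concave} if the slopes of its factors strictly
decrease. Every simplex $\phi$ of $P_+(m)$ has a concave face, its
\emph{hull}, whose polygon is the upper boundary of the convex hull of
the polygon of $\phi$. Hence $P_+(m)$ is covered by the open stars of
its concave simplices. List these simplices as $\phi_1,\phi_2,\ldots$,
so that the area between the polygon and the chord is non-increasing.
We add their open stars one at a time.

Let $\phi$ be a simplex containing $\phi_l$. If $\phi$ has a vertex
strictly above the polygon of $\phi_l$, then its hull has larger area
and occurs earlier in the list. If it has none, then its hull is
$\phi_l$, and all its other concave faces have strictly smaller area.
Therefore
$$\St(\phi_l)\cap\bigcup_{k<l}\St(\phi_k)$$
is the union of the open simplices that contain $\phi_l$ and have a
vertex strictly above its polygon.

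Write $\phi_l=(m_1,\ldots,m_r)$. The vertices of its link that lie
strictly above its polygon span the full subcomplex
$$P_+(m_1)*\cdots*P_+(m_r),$$
and they are all high for $m$. Shrinking the remaining barycentric
coordinates of the link to zero shows that the intersection above is
homotopy equivalent to this join. By hypothesis the join is empty or
contractible.

Open stars are contractible. So at each step we either add a new
contractible connected component, or leave the homotopy type unchanged.
\end{proof}

The lemma does not say that $P_+(m)$ is connected. That will come from
the analysis.

\section{Balls}

\begin{thm}\label{thm:balls}
For every component $m$, the space $\Mb(m)$ is homeomorphic to a closed
ball. Moreover, for each of the $2n$ circles, $P_+(m)$ is empty or
contractible.
\end{thm}

\begin{proof}
We use induction on $\mu(m)$. If $\mu(m)=1$, then $\Mb(m)$ is a point
and $P(m)$ is empty. So let $\mu(m)\geq2$.

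By Theorem \ref{thm:gluing} and induction, the boundary of $\Mb(m)$ is
a regular cell complex, possibly empty for all we know so far. It has
one closed cell $\Mb(m_1)\times\cdots\times\Mb(m_r)$ for each
factorization. Fix a circle, and let $B_+$ be the union of the closed
cells $\Mb(m_1)\times\Mb(m_2)$ over the high vertices $(m_1,m_2)$.

The intersection of any collection of these cells is a disjoint union
of closed cells, one for each simplex having exactly that collection of
vertices. By the nerve theorem, in the version with one simplex for
each component of each intersection, $B_+$ is homotopy equivalent to
$P_+(m)$. By Lemma \ref{lem:hn}, all connected components of $B_+$ are
contractible.

Formula \eqref{eq:asymp} has two consequences. First, if
$f(u_k)\to-\infty$, then every limit point of $u_k$ lies in $B_+$.
Second, $f$ tends to $-\infty$ at each point of the open cell of a high
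vertex.

If alternative (a) of Theorem \ref{thm:dichotomy} holds, the second
fact shows that $P_+(m)$ is empty. Suppose that alternative (b) holds.
For every $T$, the inclusion of
$$U_T=\{f\leq-T\}\cong N\times(-\infty,-T]$$
into $\Mb(m)$ is a homotopy equivalence. In particular $U_T$ is
non-empty and connected.

Using a collar of the boundary, choose an open neighborhood $O$ of
$B_+$ in $\Mb(m)$ which deformation retracts onto $B_+$. By the first
fact and compactness, $U_T\subset O$ for large $T$. By the second fact,
$U_T$ meets every connected component of $O$. So $B_+$ is non-empty and
connected. Hence $B_+$, $P_+(m)$ and $O$ are contractible. This proves
the assertion about $P_+(m)$.

By Theorem \ref{thm:rigid}, alternative (b) does hold for some circle.
For that circle, the homotopy equivalence $U_T\to\Mb(m)$ factors
through the contractible space $O$. Therefore $\Mb(m)$ is contractible.

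If its dimension is at most two, it is a ball. Otherwise its interior
is the product of $\R$ with a contractible manifold $N$ of dimension at
least two, and so is simply connected at infinity \cite{St}. Thus the
boundary of $\Mb(m)$ is simply connected. A compact contractible
topological manifold with simply connected boundary is a ball, by the
topological Poincar\'e conjecture, which is a theorem in every
dimension.
\end{proof}

\section{Index two}

It remains to identify the components. For this we need to know how the
ends of one-dimensional moduli spaces are paired. The following lemma
shows that there is never a choice. (A combinatorial pairing is used in
\cite{OSS} to prove that $\del^2=0$.)

\begin{lem}\label{lem:two}
A domain has at most three decompositions with two terms.
\end{lem}

\begin{proof}
An elementary domain is the image of a flat rectangle
$[0,a]\times[0,b]$, with horizontal sides on $\alpha$ circles. For a
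square the map is injective. For a bigon it identifies only points
related by the half turn. In both cases, $(0,0)$ and $(a,b)$ are the
only points sent to coordinates of the initial generator. The domain is
determined by its width $a$, its height $b$, and the direction in which
one of its sides leaves one of these two corners.

Call the signed length of the boundary of a domain along a circle its
\emph{displacement} on that circle. Let $D=R_1+R_2$ be a decomposition
of a domain from $\x$ to $\y$. A \emph{common corner} is a coordinate
of the intermediate generator which is a corner of both terms. There
$R_1$ and $R_2$ occupy adjacent quadrants. So of the two circles
through a common corner, one is \emph{retraced} by the second boundary
and the other is \emph{continued}.

The number of bigons among $R_1,R_2$ is the sum of the coefficients of
$D$ at the cone points. Given this number, $D$ has more non-zero
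$\alpha$ displacements when there is no common corner than when there
is one. Each generator matches the $\alpha$ circles with the $\beta$
circles, so $\x$ and $\y$ differ by a permutation, to which each square
contributes a transposition. These remarks, and one more in Case 4,
show that all decompositions of $D$ fall under the same one of the
following cases.

\smallskip
\textbf{Case 1: there is no common corner.} The two boundaries lie on
disjoint sets of circles, and can be read off from $\del D$. Only their
order is in question, so there are at most two decompositions.

\smallskip
\textbf{Case 2: two squares with one common corner.} The permutation is
a three-cycle, so there are three possibilities for the transposition
of $R_1$. In each, $R_1$ has an $\alpha$ side and a $\beta$ side on
circles not used by $R_2$. These sides are read off from $\del D$, and
determine $R_1$.

\smallskip
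\textbf{Case 3: a square and a bigon with a common corner.} The
permutation determines the two $\alpha$ circles and the two $\beta$
circles of the square. The bigon uses one of each, which gives four
possibilities. It comes first or last according as its two circles are
matched by $\x$ or by $\y$. The other two circles carry adjacent sides
of the square. These are read off from $\del D$, and determine the
square.

Regard $\del D$ as a loop of four segments. Each possibility forces
this loop to turn left through a right angle at a different one of its
four corners. If all four occurred, the loop would turn through $2\pi$,
and would lift to a closed loop in $\wt\Sigma$. But up to backtracking
it is the boundary of a square followed by the boundary of a bigon. The
first of these lifts to a closed loop and the second does not. So at
most three possibilities occur.

\smallskip
\textbf{Case 4: two squares with two common corners, where one $\alpha$
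circle and one $\beta$ circle are retraced.} Let $R_j$ have width $a_j$
and height $b_j$. The $\alpha$ displacements have absolute values
$a_1+a_2$ and $|a_1-a_2|$, and all others are zero. Thus one of them is
strictly the largest, which does not happen for two squares in Case 5.

The displacements determine the unordered pairs $\{a_1,a_2\}$ and
$\{b_1,b_2\}$. They also determine the direction in which $R_1$ starts
along the continued $\alpha$ circle. If one of the two pairs has equal
entries, there are at most two choices for $R_1$. Otherwise there are
four, and the condition $A(D)=a_1b_1+a_2b_2$ rules out two of them.

\smallskip
\textbf{Case 5: two squares with two common corners, or two bigons with
one, where all retraced circles belong to the same family.} By
symmetry, it is enough to show that there is at most one decomposition
in which the $\alpha$ circles are retraced.

The $\beta$ displacements determine the number $e=b_1+b_2$, the initial
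corners of $R_1$, and the quadrants that $R_1$ occupies there. The
$\alpha$ displacements then determine $d=a_1-a_2$. The area of $D$ is a
fixed multiple of
$$a_1b_1+a_2b_2=(a_1-d)e+db_1.$$
Suppose there are two different first terms $R$ and $R'$, of sizes
$a\times b$ and $a'\times b'$. Neither rectangle fits inside the other,
since the far corner of the smaller one maps to a coordinate of $\x$.
So we may assume $a<a'$ and $b>b'$. Equating areas gives
$(a'-a)e=d(b-b')$, and therefore
$$0<a'-a<d<a.$$

View $R$ and $R'$ as maps from their rectangles. They agree near the
origin, so $R'(p)=R(p)$ on $[0,a]\times[0,b']$. They also agree near
their far corners, so
$$R'(p)=R\bigl(p+(a-a',\,b-b')\bigr)
\quad\text{on }[a'-a,a']\times[0,b'].$$
These two subrectangles overlap, because $a'-a<a$. Thus $R$ is
invariant under a non-zero translation on an open set, which is
impossible.
\end{proof}

By Theorem \ref{thm:sw}, the decompositions of a domain $D$ of index
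two are the boundary points of $\Mb(D)$. Every component of $\Mb(D)$ is
an interval, by Theorem \ref{thm:balls}. The lemma therefore shows that
$\Mb(D)$ is either empty or a single interval, whose two ends differ by
a switch.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts (1) and (3) are Theorems \ref{thm:regular} and \ref{thm:balls}.

Each component of $\Mb(D)$ is a connected regular cell complex. Its
zero-cells are broken disks whose levels all have index one, and by
Theorem \ref{thm:sw} these are decompositions of $D$. Its one-cells
have one level of index two and all other levels of index one. By what
we have just seen, the one-cells of $\Mb(D)$ are precisely the
switches. A connected cell complex has a non-empty connected
one-skeleton, so (2) follows. Concatenation of broken disks
concatenates decompositions. Hence the components, with their product,
are the non-identity morphisms of $\Cat$.

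We construct the homeomorphisms in (4) by induction on the index. Let
$\del W(m)$ be the set of points of $W(m)$ at which some coordinate
equals $1$. Rescaling the coordinates exhibits $W(m)$ as the cone on
$\del W(m)$.

The space $\del W(m)$ is the union of the products
$W(m_1)\times\cdots\times W(m_r)$ over all factorizations. They are
attached to each other in the same way as the faces of $\Mb(m)$. So the
homeomorphisms already constructed combine to a homeomorphism
$\del W(m)\to\del\Mb(m)$. Since $\Mb(m)$ is a ball, this extends over
the cone.
\end{proof}

\section{Grid diagrams}

\begin{proof}[Proof of Theorem \ref{thm:grid}]
All regions of a grid diagram are squares, and the usual complex
structure is flat. A positive two-chain bounded by whole circles is a
non-negative sum of rows and columns. Each row and each column contains
an $X$ marking, so the diagram is admissible.

By Theorem \ref{thm:shell}, the decompositions of a positive domain $D$
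are the maximal chains of $I(D)$. In a shellable poset, any two maximal
chains are connected by moves that change one element at a time, and
these moves are switches. By Theorem \ref{thm:main}, $\Mb(D)$ is
therefore a single ball, for every non-zero positive $D$.

It follows that a factorization of this ball is just a way of writing
$D$ as an ordered sum of non-zero positive domains. The cells of
$\Mb(D)$ thus correspond to the chains in $I(D)$ containing $0$ and
$D$, with faces given by refinement. This is the face poset of the fake
moduli space. Regular cell complexes with isomorphic face posets are
homeomorphic, cell by cell.
\end{proof}

\chapter{Loose ends}

In Chapter 2 we used the flat geometry of a nice diagram to show that
its holomorphic disks are regular, and that each moduli space of
positive dimension carries a moment without critical points. In Chapter
3 we followed the flow of this moment to the boundary, and deduced that
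all the moduli spaces are unions of balls. The flow category is the
Boardman--Vogt resolution of a category generated by bigons and
squares, with relations of length two.

Two things have not been done. The first concerns framings. A stable
homotopy type requires a coherent framing of the moduli spaces, and we
have determined only the spaces and their compositions. In particular,
we have not shown that holomorphic curves produce the spectrum of
Manolescu and Sarkar. What Theorem \ref{thm:main} does show is that any
such comparison is a question about framings of explicit balls.

The second concerns domains that cross basepoints. In a general
diagram, the quadratic differential must have zeros in the regions with
basepoints, and the proof of Theorem \ref{thm:regular} fails for disks
that pass over them. In a grid diagram there are no zeros, but rows and
columns can bubble off. It would be interesting to know whether moments
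can be used to describe the resulting stratified spaces as well.

\end{document}
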